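\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\dd}{\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hopf}{\operatorname{Hopf}}
\newcommand{\Ram}{\operatorname{Ram}}
\newcommand{\Ext}{\operatorname{Ext}}

\title[Totally geodesic submanifolds of Teichm\"uller space]{Totally geodesic submanifolds of Teichm\"uller space of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

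\begin{abstract}
We classify the complex submanifolds of dimension at least three of the Teichm\"uller space of a closed surface that are totally geodesic for the Weil--Petersson metric: they are open subsets of Teichm\"uller spaces of orbifolds covered by the surface. In every dimension, we show that Weil--Petersson totally geodesic complex submanifolds are also totally geodesic for the Teichm\"uller metric. For the latter metric we prove, in every $\T_{g,n}$, that all totally geodesic complex submanifolds of dimension at least three are covering constructions.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

McMullen--Mukamel--Wright \cite{MMW} and Eskin--McMullen--Mukamel--Wright \cite{EMMW} discovered complex surfaces in moduli spaces of curves which are totally geodesic for the Teichm\"uller metric and do not arise from branched covers. Wright \cite{Wright} then proved that totally geodesic submanifolds of dimension greater than one project to algebraic subvarieties, and that each moduli space contains finitely many. Benirschke--Serv\'an \cite{BS} showed that those isometric to a Teichm\"uller space come from covers. Further restrictions are due to Benirschke \cite{Ben}, who used the linear system of Teichm\"uller differentials, and to Arana-Herrera--Wright \cite{AW}. To our knowledge it remained open whether there is an example of dimension at least three that does not come from a cover.

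\medskip
\noindent Less is known for the Weil--Petersson metric. Its isometries were determined by Masur--Wolf \cite{MW}, and Serv\'an \cite{Servan} proved that its totally geodesic subvarieties are locally rigid. Coverings of orbifolds provide examples. We know of no earlier classification, nor of a general relation with the Teichm\"uller metric.

\medskip
\noindent In this note we solve both classification problems in dimension at least three. The two metrics are linked by an idea of Tamburelli \cite{Tam}: a closed $(1,1)$-form on a holomorphic vector bundle is determined by the Hamiltonian of the circle action and by its restriction to the zero section. He used it to identify two symplectic forms on the $\mathrm{SL}(3,\mathbb R)$-Hitchin component. We apply it to the para-hyperK\"ahler structure of Mazzoli--Seppi--Tamburelli \cite{MST} on the cotangent bundle of Teichm\"uller space, and obtain an explicit potential. The Taylor series of this potential at the zero section is determined by the Weil--Petersson metric, while its growth at infinity is governed by the $L^1$ norm. Analyticity along the fibres carries information from one end to the other.

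\subsection{Statement and conventions}

Let $\Sigma$ be a closed oriented surface of genus $g$ with a set $\Pi$ of $n$ marked points, where $2g-2+n>0$, and let $\T=\T_{g,n}$ be its Teichm\"uller space. The cotangent space at $X\in\T$ is
\[
 Q(X)=H^0\big(X,K_X^2(\Pi)\big),
\]
paired with Beltrami differentials by integration. If $h$ is a conformal metric, we regard $h$, $|q|$ and $\bar q\psi/h$ as densities on $X$.

Throughout, $N\subset\T$ is a connected complex submanifold of dimension $m\geq1$, and $C_X\subset Q(X)$ is its conormal space at $X$. We call $N$ \emph{totally geodesic} if every geodesic tangent to $N$ stays in $N$ for a short time. When $N$ is a closed subset of $\T$ and the metric is the Teichm\"uller metric, this agrees with the definition in \cite{Wright}. Indeed, the geodesics tangent to $N$ at one point then fill a closed subset of $N$, which is open by invariance of domain.

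Let $p:\Sigma\to\Sigma_0$ be a branched cover with ramification set $\Ram(p)$, and let $B\subset\Sigma_0$ be a finite set such that
\begin{equation}\label{eq:cover}
 p^{-1}(B)=\Pi\cup\Ram(p).
\end{equation}
Pulling back complex structures embeds $\T(\Sigma_0,B)$ in $\T$, holomorphically and isometrically for the Teichm\"uller metrics. The image is called a \emph{covering construction}. When $n=0$, we call it \emph{uniform} if the ramification index is constant on each fibre of $p$, that is, if $p$ is a covering of orbifolds.

\begin{theorem}\label{thm:WP}
Let $n=0$, and let $N\subset\T$ be totally geodesic for the Weil--Petersson metric. We do not assume that $N$ is closed.
\begin{enumerate}[\rm(i)]
\item $N$ is totally geodesic for the Teichm\"uller metric.
\item If $m\geq3$, then $N$ is an open subset of a uniform covering construction.
\end{enumerate}
Conversely, every uniform covering construction is totally geodesic for the Weil--Petersson metric.
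\end{theorem}

\begin{theorem}\label{thm:Teich}
Let $N\subset\T_{g,n}$ be closed and totally geodesic for the Teichm\"uller metric. If $m\geq3$, then $N$ is a covering construction.
\end{theorem}

\noindent The surfaces of \cite{MMW,EMMW} show that the bound in Theorem~\ref{thm:Teich} is sharp. We do not classify the Weil--Petersson totally geodesic submanifolds of dimension one or two. For closed $N$, however, part (i) and \cite{Wright} show that those of dimension two project to finitely many algebraic subvarieties in each genus.

\begin{corollary}\label{cor:dim}
Let $n=0$ and $g\geq3$. A closed submanifold $N\neq\T$ that is totally geodesic for one of the two metrics has $m\leq2g-1$. Equality holds only for the fixed loci of hyperelliptic involutions.
\end{corollary}

The proof of Theorem~\ref{thm:WP} rests on a family of orthogonality relations between the conormal space and a complement of it. This family interpolates between the $L^2$ and the $L^1$ pairings. Its leading term at infinity produces a branched cover, and the next term forces the ramification to be uniform. Theorem~\ref{thm:Teich} uses only the $L^1$ relation, which is studied in Section~\ref{sec:factor}.

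\section{The Hamiltonian circle action on the cotangent bundle}

In this section and the next two, $n=0$. Let $\sigma$ be the hyperbolic metric of $X$. For $q\in Q(X)$ there is a unique conformal metric $h_q$ of curvature
\begin{equation}\label{eq:Gauss}
 K_{h_q}=-1+\frac{|q|^2}{h_q^2};
\end{equation}
see \cite{Wolf,KS}. It is the induced metric on the maximal surface in anti-de Sitter space with second fundamental form $\operatorname{Re}q$. If $h_q=e^{2u}\sigma$, then \eqref{eq:Gauss} is the Euler--Lagrange equation of the strictly convex functional
\[
 \mathcal F(q,u)=\int_X\Big(|\nabla u|_\sigma^2+e^{2u}-1-2u+\frac{|q|^2}{\sigma^2}e^{-2u}\Big)\sigma .
\]
We define two functions on $T^*\T$ by
\[
 \Phi(q)=\min_u\mathcal F(q,u),\qquad
 H(q)=\int_X\frac{|q|^2}{h_q}=\operatorname{Area}(h_q)-4\pi(g-1).
\]
The last equality is the Gauss--Bonnet formula. Given holomorphic coordinates $x^i$ on $\T$, we write covectors as $\sum\xi_i\,\dd x^i$. Subscripts denote partial derivatives.

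\begin{lemma}\label{lem:Phi}
The function $\Phi$ is smooth, is invariant under $q\mapsto e^{i\theta}q$, and vanishes on the zero section. Both $\Phi$ and its first derivatives are real analytic along the fibres. For $q,\psi\in Q(X)$,
\begin{equation}\label{eq:dPhi}
 \dd_q\Phi(\psi)=2\operatorname{Re}\int_X\frac{\bar q\psi}{h_q}.
\end{equation}
In particular, $\sum_j\xi_j\Phi_{\xi_j}=H$.
\end{lemma}

\begin{proof}
The linearization of the equation for $u$ is the Laplacian minus a positive function, so it is invertible. By the implicit function theorem, $u$ depends smoothly on $(X,q)$ and real analytically on $q$. Since $u$ is a critical point, the first derivatives of $\Phi$ are the partial derivatives of $\mathcal F$ with $u$ held fixed. This gives their analyticity and formula \eqref{eq:dPhi}. The remaining assertions follow from the definitions.
\end{proof}

\noindent Mazzoli--Seppi--Tamburelli \cite{MST} construct a para-hyperK\"ahler structure $(\mathbf g,\mathbf I,\mathbf J,\mathbf K)$ on $T^*\T$. Here $\mathbf I^2=-1$, $\mathbf J^2=1$ and $\mathbf K=\mathbf I\mathbf J=-\mathbf J\mathbf I$. We use the following properties, proved there.
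\begin{enumerate}[(P1)]
\item Up to sign, $\mathbf I$ is the complex structure of $T^*\T$. Up to conjugation and a nonzero constant, $\omega_{\mathbf J}+i\omega_{\mathbf K}$ is the canonical form $\Omega=\sum\dd\xi_i\wedge\dd x^i$.
\item The form $\omega_{\mathbf I}$ restricts on the zero section to a nonzero multiple of the Weil--Petersson form.
\item The rotation of the fibres is Hamiltonian for $\omega_{\mathbf I}$, and the Hamiltonian is a nonzero multiple of $\operatorname{Area}(h_q)$.
\item The Mess diffeomorphism $T^*\T\to\T\times\T$ carries the eigendistributions of $\mathbf J$ to the two factors.
\end{enumerate}
Let $\Hopf(X,Y)\in Q(X)$ be the Hopf differential of the harmonic map from $X$ to the hyperbolic surface $Y$. By \cite{KS}, property (P4) implies that the leaves of one eigendistribution of $\mathbf J$ are the graphs
\begin{equation}\label{eq:leaves}
 X\longmapsto c_0\Hopf(X,Y),\qquad Y\in\T,
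\end{equation}
for a constant $c_0\neq0$.

\begin{lemma}[{\cite[Lemma 5.1]{Tam}}]\label{lem:radial}
Let $\pi:E\to S$ be a holomorphic vector bundle with zero section $j$, and let $\Theta$ generate the rotation of the fibres. If $\Delta$ is a closed real $(1,1)$-form with $\iota_\Theta\Delta=0$, then $\Delta=\pi^*j^*\Delta$.
\end{lemma}

\noindent Let $\omega$ be the multiple of $\omega_{\mathbf I}$ for which $\iota_\Theta\omega=-\dd H$.

\begin{proposition}\label{prop:potential}
Locally on $\T$ we have $\omega=i\partial\bar\partial\K$ with $\K=\kappa+\Phi$, where $\kappa(x)$ is any potential for $j^*\omega$. Moreover, for a constant $c\neq0$ and every $i$,
\begin{equation}\label{eq:PDE}
 \sum_k\big(\K_{x^i\bar x^k}H_{\bar\xi_k}-\Phi_{x^i\bar\xi_k}H_{\bar x^k}\big)=c\,\xi_i .
\end{equation}
\end{proposition}

\begin{proof}
Since $\Phi$ is invariant under rotations, Lemma~\ref{lem:Phi} gives
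\[
 \iota_\Theta(i\partial\bar\partial\Phi)=-\dd\Big(\sum_j\xi_j\Phi_{\xi_j}\Big)=-\dd H .
\]
Thus $\omega$ and $i\partial\bar\partial\Phi$ have the same Hamiltonian, and the second form restricts to zero on the zero section. Lemma~\ref{lem:radial} proves the first claim.

Let $\mathsf H$ be the complex Hessian matrix of $\K$. The endomorphism $\mathbf J$ is antilinear, so we can write $\mathbf Jv=\mathsf J\bar v$. By (P1), the matrix of $\Omega$ satisfies
\begin{equation}\label{eq:J}
 \Omega=a\,\mathsf H\bar{\mathsf J}
\end{equation}
for a constant $a\neq0$. The identity $\mathbf J^2=1$ then becomes $\mathsf H\Omega^{-1}\mathsf H^T=|a|^{-2}\Omega$. Its $(x^i,\xi_j)$ entry is
\[
 \sum_k\big(\K_{x^i\bar x^k}\K_{\xi_j\bar\xi_k}-\K_{x^i\bar\xi_k}\K_{\xi_j\bar x^k}\big)=c\,\delta_{ij}.
\]
Multiplying by $\xi_j$ and summing over $j$, we obtain \eqref{eq:PDE}.
\end{proof}

\noindent By rotation invariance, the Taylor series of $\Phi$ along the zero section is $\sum_{r\geq1}\Phi^r$, where $\Phi^r$ has bidegree $(r,r)$ in $(\xi,\bar\xi)$. The Taylor series of $H$ is $\sum r\Phi^r$. By (P2), the matrix $(\kappa_{x^i\bar x^k})$ is invertible, so we can define functions $v^i$ by
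\[
 \sum_iv^i\kappa_{x^i\bar x^k}=\bar\xi_k .
\]
We contract \eqref{eq:PDE} with $v^i$ and compare bidegrees. This gives $\Phi^1=c\sum_iv^i\xi_i$ and, for $r\geq2$,
\begin{equation}\label{eq:recursion}
 r^2\Phi^r=-\sum_{\substack{a+b=r\\a,b\geq1}}b\sum_{i,k}v^i\Big(\Phi^a_{x^i\bar x^k}\Phi^b_{\bar\xi_k}-\Phi^a_{x^i\bar\xi_k}\Phi^b_{\bar x^k}\Big).
\end{equation}

\begin{remark}
The recursion shows that the germ of the Weil--Petersson metric at $X$ determines $\Phi$ on all of $Q(X)$. It is a split-signature form of the uniqueness of the hyperK\"ahler extensions of Feix \cite{Feix} and Kaledin \cite{Kaledin}. What matters here is that the extension exists on whole fibres and has an explicit Hamiltonian.
\end{remark}

\section{The potential along a totally geodesic submanifold}

Let $N$ be totally geodesic for the Weil--Petersson metric. Then $TN$ is parallel along $N$, and so is its orthogonal complement $\nu$. Since the metric is K\"ahler, $\nu$ is a holomorphic subbundle. Let $W_X\subset Q(X)$ be the annihilator of $\nu_X$. Then
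\[
 Q(X)=W_X\oplus C_X,
\]
and the spaces $W_X$ form a holomorphic bundle of rank $m$ over $N$. We denote its total space by $M\subset T^*\T$.

Choose holomorphic coordinates $x=(x',x'')$ such that $N=\{x''=0\}$ and the vectors $\partial/\partial x''$ span $\nu$ along $N$. Then $M=\{x''=0,\ \xi''=0\}$, and the vectors $\partial/\partial\xi''$ span $C_X$. We call the variables $x'',\xi''$ and their conjugates \emph{normal}, and the other variables \emph{tangent}.

We have $\kappa_{x''\bar x'}=0$ on $N$, so the restriction of $\kappa_{x''}$ to $N$ is a holomorphic function $f(x')$. After subtracting the pluriharmonic function $2\operatorname{Re}(f(x')\cdot x'')$ from $\kappa$, we may assume that $\kappa_{x''}=0$ on $N$.

\begin{lemma}\label{lem:even}
All first derivatives of $\K$ in the normal variables vanish on $M$.
\end{lemma}

\begin{proof}
Call a function \emph{odd} if it vanishes on $M$, and \emph{even} if its first normal derivatives vanish on $M$. Even functions form an algebra, odd functions form an ideal, and a product of two odd functions is even. Tangent derivatives preserve both classes. A normal derivative of an even function is odd.

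The function $\kappa$ is even. Hence $\kappa_{x^i\bar x^k}$ is even when both indices are tangent, and odd when exactly one is normal. The block inversion formula shows that the inverse matrix has the same two properties. It follows that $v^i$ is even for tangent $i$ and odd for normal $i$. In particular $\Phi^1$ is even.

Suppose that $\Phi^a$ is even for all $a<r$. Each term of \eqref{eq:recursion} has the form $v^iA_{ik}w^k$, where $A_{ik}$ is a second derivative of an even function and $w^k$ is a first derivative of an even function. There are three cases.
\begin{itemize}
\item If $i$ and $k$ are tangent, all three factors are even.
\item If exactly one index is normal, then $A_{ik}$ is odd, and so is one of $v^i$, $w^k$.
\item If both are normal, then $v^i$ and $w^k$ are odd.
\end{itemize}
In each case the term is even, so $\Phi^r$ is even.

The restriction of a first normal derivative of $\Phi$ to the vector space $W_X$ therefore has vanishing Taylor series at the origin. It is real analytic by Lemma~\ref{lem:Phi}, so it vanishes identically.
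\end{proof}

\noindent We apply this to the derivatives in $\xi''$. Using \eqref{eq:dPhi} for $\psi$ and for $i\psi$, we obtain:

\begin{corollary}\label{cor:orth}
For every $X\in N$, $q\in W_X$ and $\psi\in C_X$,
\[
 \int_X\frac{\bar q\psi}{h_q}=0 .
\]
\end{corollary}

\section{The comparison at infinity}

Fix $q,\psi\in Q(X)$ with $q\neq0$. For $P\in X$ put $e_P=\operatorname{ord}_Pq+2$, and choose a coordinate $\zeta$ centred at $P$ in which $q=\zeta^{e_P-2}\dd\zeta^2$. Let $r_P(\psi/q)$ be the constant term of the Laurent series of $\psi/q$ in this coordinate.

\begin{lemma}\label{lem:expansion}
There is $\varepsilon>0$ such that, as $t\to+\infty$,
\[
 \int_X\frac{t\bar q\psi}{h_{tq}}
 =\int_X\frac{\bar q\psi}{|q|}
 -\frac{\pi}{4t}\sum_P\Big(e_P-\frac4{e_P}\Big)r_P(\psi/q)+O\big(e^{-\varepsilon\sqrt t}\big).
\]
Only the zeros of $q$ contribute to the sum.
\end{lemma}

\begin{proof}
Write $h_{tq}=t|q|e^w$. We allow $\varepsilon$ to decrease from line to line.

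\smallskip
\noindent\emph{Step 1: localization.}
By Minsky's estimates \cite[\S3]{Minsky} (see also \cite{DN}), we have $w\geq0$, and $w=O(e^{-\varepsilon\sqrt t})$ on compact sets containing no zero of $q$. By elliptic regularity, the derivatives of $w$ satisfy the same bound. The difference of the two integrals is
\[
 \int_X\frac{\bar q\psi}{|q|}-\int_X\frac{t\bar q\psi}{h_{tq}}
 =\int_X\frac\psi q\,(1-e^{-w})\,|q| .
\]
It is therefore enough to estimate the last integral over a fixed small disc $D=\{|\zeta|<\delta\}$ around each zero $P$. Put $e=e_P$.

\smallskip
\noindent\emph{Step 2: rotational symmetry.}
The smooth function $U=\log(h_{tq}/|\dd\zeta|^2)$ satisfies
\[
 \Delta U=2\big(\exp(U)-t^2|\zeta|^{2e-4}\exp(-U)\big).
\]
This equation is invariant under rotations of $D$, and its right-hand side increases with $U$. By the maximum principle, the difference between $U$ and any rotate of $U$ is bounded by its boundary values. These are $O(e^{-\varepsilon\sqrt t})$ by Step 1. Hence $1-e^{-w}$ differs from its circular average by $O(e^{-\varepsilon\sqrt t})$, uniformly on $D$. Since $|\psi|$ is integrable,
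\[
 \int_D\frac\psi q(1-e^{-w})|q|
 =r_P(\psi/q)\int_D(1-e^{-w})|q|+O\big(e^{-\varepsilon\sqrt t}\big).
\]

\smallskip
\noindent\emph{Step 3: a conservation law.}
Let $z$ be the flat coordinate of $tq$ centred at $P$. It is defined up to sign, on a cone of angle $\pi e$. Equation \eqref{eq:Gauss} reads $w_{z\bar z}=\sinh w$. It follows that the form
\[
 \alpha=\big(w_{zz}-\tfrac12w_z^2\big)\dd z+(1-e^{-w})\,\dd\bar z
\]
is closed. The form $z\alpha$ is single valued on $D\setminus\{P\}$, and
\[
 \dd(z\alpha)=(1-e^{-w})\,\dd z\wedge\dd\bar z=-2i\,(1-e^{-w})\,t|q| .
\]
Near $P$, the function $w+(2-4/e)\log|z|$ is smooth in $\zeta$. Therefore
\[
 z^2\big(w_{zz}-\tfrac12w_z^2\big)\longrightarrow\tfrac12\big(1-4/e^2\big)\qquad\text{as }z\to0 .
\]
The integral of $z\alpha$ over a shrinking circle around $P$ thus tends to $\frac{i\pi}2(e-4/e)$. Its integral over $\partial D$ is exponentially small by Step 1. Stokes' theorem gives
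\[
 t\int_D(1-e^{-w})|q|=\frac\pi4\Big(e-\frac4e\Big)+O\big(e^{-\varepsilon\sqrt t}\big),
\]
which completes the proof.
\end{proof}

\noindent Corollary~\ref{cor:orth} applies to $tq$ for every $t>0$, so both terms of the expansion vanish.

\begin{proposition}\label{prop:relations}
Let $N$ be totally geodesic for the Weil--Petersson metric. For every $X\in N$, $q\in W_X\setminus\{0\}$ and $\psi\in C_X$,
\begin{align}
 \int_X\frac{\bar q\psi}{|q|}&=0,\label{eq:first}\\
 \sum_P\Big(e_P-\frac4{e_P}\Big)r_P(\psi/q)&=0.\label{eq:second}
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:WP}(i)]
The map $q\mapsto\|q\|_1[\bar q/|q|]$ is a homeomorphism from $Q(X)$ onto $T_X\T$. By \eqref{eq:first}, it sends $W_X$ into $T_XN$. These two spaces have the same dimension, so the map between them is onto by invariance of domain. It remains to show that the Teichm\"uller geodesic defined by $q\in W_{X_*}\setminus\{0\}$, with $X_*\in N$, stays in $N$ for a short time.

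By Lemma~\ref{lem:even}, the matrix $\mathsf H$ is block diagonal along $M$ with respect to the tangent and normal variables. The same is true of $\Omega$. By \eqref{eq:J}, the antilinear involution $\mathbf J$ preserves $TM$, and its eigenspaces in $TM$ have real dimension $2m$. So if one of the graphs \eqref{eq:leaves} meets $M$ over a point of $N$, it lies in $M$ over a neighbourhood of that point in $N$. The condition is also closed, and $N$ is connected. Hence, for every $Y\in\T$,
\begin{equation}\label{eq:hopf}
 \Hopf(X_*,Y)\in W_{X_*}\quad\Longrightarrow\quad\Hopf(X,Y)\in W_X\ \text{ for all }X\in N .
\end{equation}

Wolf \cite{Wolf} proved that, for each $X$, the map $\Hopf(X,\cdot)$ is a homeomorphism $\T\to Q(X)$ which identifies Thurston's compactification with the radial one. The ray of a differential corresponds to its vertical foliation. Let $\lambda$ be the vertical foliation of $q$, and let $q_\lambda(X)$ be the differential on $X$ with vertical foliation $\lambda$, which is continuous in $X$ \cite{HM}. Define $Y_t$ by $\Hopf(X_*,Y_t)=tq$. Letting $t\to\infty$ in \eqref{eq:hopf}, we find that $q_\lambda(X)\in W_X$ for all $X\in N$.

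By \eqref{eq:first}, the continuous unit vector field $[\bar q_\lambda/|q_\lambda|]$ is tangent to $N$. Peano's theorem provides an integral curve in $N$ through $X_*$. By Gardiner's formula \cite{Gardiner}, the logarithm of the extremal length $\Ext_\lambda$ varies monotonically at speed $2$ along this curve. The function $\log\Ext_\lambda$ is $2$-Lipschitz for the Teichm\"uller metric \cite{Kerckhoff}. Hence the curve minimizes distance, and it is the Teichm\"uller geodesic defined by $q$.
\end{proof}

\section{A factorization lemma}\label{sec:factor}

We now allow marked points. We say that $N$ is \emph{$L^1$-split} if there is a holomorphic subbundle $W$ of $T^*\T|_N$ such that $Q(X)=W_X\oplus C_X$ and \eqref{eq:first} holds for all $X\in N$, $q\in W_X\setminus\{0\}$ and $\psi\in C_X$. Throughout this section $N$ is $L^1$-split and $m\geq3$.

Fix $X\in N$. The linear system $W_X$ defines a map $X\to\PP^{m-1}$. Let $X_0$ be the normalization of its image, let
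\[
 p:X\longrightarrow X_0
\]
be the induced map, and let $d$ be its degree. The ratio of two elements of $W_X$ is the pullback of a meromorphic function on $X_0$.

The image curve spans $\PP^{m-1}$, so its degree is at least two. Since $K_X^2(\Pi)$ has degree $4g-4+n$, we obtain
\begin{equation}\label{eq:degree}
 2d\leq4g-4+n .
\end{equation}
We shall use the following consequence of Riemann--Roch: for an effective divisor $D$,
\begin{equation}\label{eq:RR}
 \deg D<2g-2+n\quad\Longrightarrow\quad Q(X)\to H^0\big(K_X^2(\Pi)|_D\big)\text{ is onto}.
\end{equation}

Fix $q\in W_X\setminus\{0\}$. Choose a disc in $X_0$, with coordinate $y$, whose preimage consists of $d$ discs containing no marked point and no zero of $q$. On the $j$-th sheet, write
\[
 q=s_j(y)^2\,\dd y^2,\qquad\psi=\psi_j(y)\,\dd y^2 .
\]

The next lemma is an infinitesimal analogue of Rudin's equimeasurability theorem \cite{Rudin}. That theorem was brought into Teichm\"uller theory by Markovic \cite{Markovic}, and was applied to isometric submersions and embeddings in \cite{GG,BS}.

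\begin{lemma}\label{lem:push}
For every $\psi\in C_X$ and all $y,y'$ in the disc,
\begin{equation}\label{eq:polar}
 \sum_{j=1}^d\frac{\psi_j(y)}{s_j(y)}\,\overline{s_j(y')}=0 .
\end{equation}
\end{lemma}

\begin{proof}
Complete $q$ to a basis $q,q_1,\dots,q_{m-1}$ of $W_X$, and put
\[
 G=(q_1/q,\dots,q_{m-1}/q),\qquad\mu=\bar q\psi/|q| .
\]
Then $\mu$ is a finite complex measure without atoms, and $G$ maps $\mu$-almost every point to $\C^{m-1}$. Let $\ell$ be a nonzero linear form on $\C^{m-1}$, and let $k(z)=\bar z/|z|$. For $a\in\C$, we apply \eqref{eq:first} to $(\ell\circ G-a)q\in W_X$. This shows that $\mu_\ell=(\ell\circ G)_*\mu$ satisfies
\[
 \int_\C k(z-a)\,\dd\mu_\ell(z)=0\qquad\text{for all }a\in\C .
\]

Since $k=2\partial_z|z|$, its Fourier transform away from the origin is a nonzero multiple of $\bar\eta/|\eta|^3$. This function is smooth and has no zeros. So every Schwartz function whose Fourier transform has compact support away from the origin is the convolution of $k$ with a Schwartz function, and has integral zero against $\mu_\ell$. The continuous function $\widehat{\mu_\ell}$ therefore vanishes off the origin, and $\mu_\ell=0$.

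Every real linear form on $\C^{m-1}$ is the real part of some $\ell$. Hence the Fourier transform of $G_*\mu$ vanishes, and $G_*\mu=0$. The map $X_0\to\PP^{m-1}$ is injective outside a finite set, so $p_*\mu=0$.

The density of $p_*\mu$ on the disc is the left-hand side of \eqref{eq:polar} with $y'=y$. That expression is holomorphic in $y$ and antiholomorphic in $y'$. As it vanishes on the diagonal, it vanishes identically.
\end{proof}

\begin{lemma}\label{lem:ratios}
The ratios $s_j/s_k$ are constant.
\end{lemma}

\begin{proof}
The statement does not depend on the choices of $q$, $y$ and the square roots $s_j$, and we may shrink the disc. Fix a point $y_0$ of the disc, and let $F$ be its fibre. Consider the evaluation map
\[
 \operatorname{ev}:Q(X)\longrightarrow\C^d,\qquad\psi\longmapsto\big(\psi_j(y_0)/s_j(y_0)\big)_j ,
\]
and let $Z$ be its image. Write $s(y)=(s_1(y),\dots,s_d(y))$.

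\smallskip
\noindent\emph{Step 1: $s(y)\in Z$ for every $y$.}
This is clear if $Z=\C^d$. Otherwise, \eqref{eq:degree} and \eqref{eq:RR} force $n=0$ and $d=2g-2$. The bundle $K_X^2(-F)$ is then special of degree $2g-2$, so $F$ is a canonical divisor and $Z$ is a hyperplane.

Equality in \eqref{eq:degree} means that $W_X$ has no base points and that the image curve is a conic. Thus $X_0=\PP^1$ and $p=\omega_1/\omega_0$, where $\omega_0,\omega_1$ are holomorphic $1$-forms without common zeros, and $W_X$ is spanned by $\omega_0^2,\omega_0\omega_1,\omega_1^2$. We may take $y=\omega_1/\omega_0$ and $q=\omega_0^2$, with $\omega_0=s_j\,\dd y$ on the $j$-th sheet.

The residue theorem for $\psi/(\omega_1-y_0\omega_0)$ shows that $Z$ is the hyperplane of vectors whose coordinates sum to zero. The trace of $\omega_0$ is a holomorphic $1$-form on $\PP^1$, so $\sum_js_j(y)=0$. Hence $s(y)\in Z$ in this case too.

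\smallskip
\noindent\emph{Step 2: conclusion.}
The space $\operatorname{ev}(W_X)$ is the line spanned by $s(y_0)$. Since $Q(X)=W_X\oplus C_X$, the subspace $\operatorname{ev}(C_X)$ has codimension at most one in $Z$. By \eqref{eq:polar}, every vector $s(y')$ is orthogonal to this subspace for the standard Hermitian product. By Step 1, all the vectors $s(y')$ therefore lie on a single line.
\end{proof}

\noindent For a quadratic differential $\psi$ on $X$, we denote by $\tr\psi$ its sum over the sheets of $p$. Let $y$ be a coordinate centred at $b\in X_0$, and write $y=\zeta^e$ near a point $P\in p^{-1}(b)$. Suppose that, at each such point,
\begin{equation}\label{eq:jet}
 \psi=a_P\,p^*(\dd y^2/y)+O(\zeta^{e-1})\,\dd\zeta^2 ,
\end{equation}
where $p^*(\dd y^2/y)=e^2\zeta^{e-2}\dd\zeta^2$. If $e(P)$ denotes the ramification index, then
\begin{equation}\label{eq:trace}
 \tr\psi=\Big(\sum_{P\in p^{-1}(b)}e(P)\,a_P\Big)\frac{\dd y^2}y+\text{holomorphic terms}.
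\end{equation}

\begin{proposition}\label{prop:cover}
If $N$ is $L^1$-split and $m\geq3$, then $N$ is an open subset of a covering construction. More precisely, put $B=p(\Pi\cup\Ram(p))$. For $X$ in a nonempty open subset of $N$, condition \eqref{eq:cover} holds, $N$ lies in the covering construction defined by $p$, and
\[
 W_X=p^*Q(X_0,B),\qquad C_X=\ker(\tr),
\]
where $Q(X_0,B)=H^0(X_0,K_{X_0}^2(B))$. For each $b\in B$, the numbers $a_P$ in \eqref{eq:jet} can be prescribed arbitrarily by elements of $Q(X)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the family of covers.}
The bundle $W$ defines a meromorphic map from the universal curve over $N$ to $\PP(W^*)$. We normalize its image and apply generic smoothness. Over a small nonempty open set $N_0\subset N$, the maps $p$ then form a holomorphic family in which the degree, the ramification indices, and the incidences among marked points, ramification points and fibres are constant.

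Such a family is trivialized by diffeomorphisms of $(X_0,B)$ and their lifts to $X$. Hence every point of $N_0$ is obtained by pulling back a complex structure on $(X_0,B)$. In particular, every tangent vector to $N_0$ is represented by the pullback of a Beltrami differential on $X_0$. From now on $X\in N_0$.

\smallskip
\noindent\emph{Step 2: $W_X$ is pulled back from $X_0$.}
Let $q\in W_X\setminus\{0\}$. Since $q\notin C_X$, it pairs nontrivially with some $p^*\mu$, so $\tr q\neq0$. On the $j$-th sheet, the meromorphic function $q/p^*\tr q$ equals $s_j^2/\sum_ks_k^2$. This is constant by Lemma~\ref{lem:ratios}. As $X$ is connected, $q$ is a constant multiple of $p^*\tr q$.

We may therefore take all the $s_j$ equal, and \eqref{eq:polar} gives $\tr\psi=0$ for every $\psi\in C_X$. Since the trace is injective on $W_X$, we conclude that
\begin{equation}\label{eq:Wtrace}
 C_X=\ker(\tr),\qquad W_X=p^*\tr Q(X).
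\end{equation}
Traces of integrable differentials are integrable, so $\tr Q(X)\subset Q(X_0,B)$.

\smallskip
\noindent\emph{Step 3: the fibres over $B$.}
Let $b\in B$, and put
\[
 D=\sum_{P\in p^{-1}(b)}(e(P)-1)P+\sum_{P\in p^{-1}(b)\cap\Pi}P .
\]
We have $\deg D\leq d$, with strict inequality when $n=0$. By \eqref{eq:degree}, it follows that $\deg D<2g-2+n$. So \eqref{eq:RR} allows us to prescribe $a_P$ in \eqref{eq:jet} at all the points of $p^{-1}(b)$ which are ramified or marked. At the other points, \eqref{eq:jet} holds with $a_P=0$.

There is at least one ramified or marked point over $b$. By \eqref{eq:trace}, some $\psi\in Q(X)$ has a trace with a simple pole at $b$. By \eqref{eq:Wtrace}, the pullback $p^*\tr\psi$ belongs to $Q(X)$. It has a pole at every unramified point over $b$, so all these points are marked. This proves \eqref{eq:cover}, and shows that all the numbers $a_P$ can be prescribed.

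\smallskip
\noindent\emph{Step 4: dimensions.}
Condition \eqref{eq:cover} gives $p^*Q(X_0,B)\subset Q(X)$. Taking traces, we find that $\tr Q(X)=Q(X_0,B)$. Thus $W_X=p^*Q(X_0,B)$, and the covering construction defined by $p$ has dimension $m$. It contains $N_0$ by Step 1. It is a closed complex submanifold and $N$ is connected, so it contains $N$, necessarily as an open subset.
\end{proof}

\section{Proof of the classification}

\begin{proof}[Proof of Theorem~\ref{thm:Teich}]
Let $W_X$ consist of $0$ and the differentials in $Q(X)$ whose Teichm\"uller geodesics lie in $N$. It is known that these sets form a holomorphic subbundle of $T^*\T|_N$ of rank $m$ \cite{Wright,BS}. Indeed, their union is a complex analytic cone which maps bijectively onto $T^*N$ by restriction, and the inverse map is holomorphic and homogeneous, hence linear on the fibres.

For $q\in W_X\setminus\{0\}$, the vector $[\bar q/|q|]$ is tangent to $N$. This is exactly \eqref{eq:first}. Since $q$ pairs positively with that vector, $W_X\cap C_X=0$. Thus $N$ is $L^1$-split. By Proposition~\ref{prop:cover}, it is open in a covering construction. It is also closed, and covering constructions are connected, so the two coincide.
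\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:WP}(ii) and of the converse]
By Proposition~\ref{prop:relations}, $N$ is $L^1$-split. Choose $X$ and $p$ as in Proposition~\ref{prop:cover}, and fix $b\in B$. We must show that $e(P)$ is constant on $p^{-1}(b)$.

\smallskip
\noindent\emph{Step 1: a conormal vector.}
Let $(a_P)_{P\in p^{-1}(b)}$ satisfy $\sum e(P)a_P=0$, and choose $\psi'\in Q(X)$ with the expansions \eqref{eq:jet}. By \eqref{eq:trace}, $\tr\psi'$ is holomorphic at $b$. Its pullback then vanishes to order at least $2e(P)-2$ at $P$. Hence
\[
 \psi=\psi'-\frac1d\,p^*\tr\psi'
\]
has the same expansions \eqref{eq:jet} and belongs to $\ker(\tr)=C_X$.

\smallskip
\noindent\emph{Step 2: the second relation.}
For $b'\in B$ and $q_0\in Q(X_0,B)$, let $\rho_{b'}(q_0)$ be the coefficient of the pole of $q_0$ at $b'$. At $b$ we use the coordinate $y$. Suppose that all these coefficients are nonzero, and apply \eqref{eq:second} to $q=p^*q_0$. At the points over $B$ we have $e_P=e(P)$.

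Over a zero of $q_0$, the map $p$ is unramified, and the natural coordinates of $q$ are pulled back from $X_0$. The corresponding terms of \eqref{eq:second} cancel because $\tr\psi=0$. At a point $P$ over $b$, the function $\psi/q$ is holomorphic, with value $a_P/\rho_b(q_0)$. Therefore
\begin{equation}\label{eq:pole}
 \frac4{\rho_b(q_0)}\sum_{P\in p^{-1}(b)}\frac{a_P}{e(P)}
 =\sum_{P\in p^{-1}(B\setminus\{b\})}\Big(e(P)-\frac4{e(P)}\Big)r_P(\psi/q).
\end{equation}

\smallskip
\noindent\emph{Step 3: removing the pole at $b$.}
Let $g_0$ be the genus of $X_0$. Since $3g_0-3+|B|=m\geq3$ and $B\neq\emptyset$, we have $2g_0+|B|\geq5$. By Riemann--Roch, the functionals $\rho_{b'}$ are nonzero and pairwise linearly independent. So we can let $q_0$ converge to a differential for which $\rho_b$ vanishes and no other $\rho_{b'}$ does.

At the points over $B\setminus\{b\}$, the order of $q$ does not jump in the limit. The right-hand side of \eqref{eq:pole} thus stays bounded, and we deduce that
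\[
 \sum_Pe(P)\,a_P=0\quad\Longrightarrow\quad\sum_P\frac{a_P}{e(P)}=0 .
\]
The vectors $(e(P))_P$ and $(1/e(P))_P$ are therefore proportional, so $e(P)$ is constant on $p^{-1}(b)$. This proves (ii).

\smallskip
\noindent\emph{Step 4: the converse.}
Let $p:\Sigma\to\Sigma_0$ define a uniform covering construction $N$, and let $\widetilde\Sigma\to\Sigma_0$ be its Galois closure. Since the ramification is uniform, $\widetilde\Sigma\to\Sigma$ is unbranched. The pullback $\T(\Sigma)\to\T(\widetilde\Sigma)$ is then a homothetic embedding for the Weil--Petersson metrics. It maps $N$ onto the fixed locus of the Galois group, which is totally geodesic in $\T(\widetilde\Sigma)$. Hence $N$ is totally geodesic in $\T(\Sigma)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
We may assume that $m\geq3$. Then $N$ is a covering construction of degree $d\geq2$, and every point over $B$ is ramified. The Riemann--Hurwitz formula gives
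\[
 2g-2\geq d\Big(2g_0-2+\frac{|B|}2\Big)=\frac d2\,(m+g_0-1)\geq m+g_0-1 .
\]
Hence $m\leq2g-1$, and equality requires $g_0=0$ and $d=2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} F. Arana-Herrera and A. Wright, \emph{The geometry of totally geodesic subvarieties of moduli spaces of Riemann surfaces}, preprint (2024).

\bibitem{Ben} F. Benirschke, \emph{Totally geodesic subvarieties of the moduli space of curves and linear systems}, preprint (2024).

\bibitem{BS} F. Benirschke and C. Serv\'an, \emph{Isometric embeddings of Teichm\"uller spaces are covering constructions}, Adv. Math. (2024).

\bibitem{DN} D. Dumas and A. Neitzke, \emph{Asymptotics of Hitchin's metric on the Hitchin section}, Comm. Math. Phys. 367 (2019).

\bibitem{EMMW} A. Eskin, C. McMullen, R. Mukamel and A. Wright, \emph{Billiards, quadrilaterals and moduli spaces}, J. Amer. Math. Soc. 33 (2020).

\bibitem{Feix} B. Feix, \emph{Hyperk\"ahler metrics on cotangent bundles}, J. Reine Angew. Math. 532 (2001).

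\bibitem{Gardiner} F. Gardiner, \emph{Measured foliations and the minimal norm property for quadratic differentials}, Acta Math. 152 (1984).

\bibitem{GG} D. Gekhtman and M. Greenfield, \emph{Isometric submersions of Teichm\"uller spaces are forgetful}, Israel J. Math. (2022).

\bibitem{HM} J. Hubbard and H. Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).

\bibitem{Kaledin} D. Kaledin, \emph{Hyperk\"ahler structures on total spaces of holomorphic cotangent bundles}, preprint (1997).

\bibitem{Kerckhoff} S. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980).

\bibitem{KS} K. Krasnov and J.-M. Schlenker, \emph{Minimal surfaces and particles in 3-manifolds}, Geom. Dedicata 126 (2007).

\bibitem{Markovic} V. Markovic, \emph{Biholomorphic maps between Teichm\"uller spaces}, Duke Math. J. 120 (2003).

\bibitem{MW} H. Masur and M. Wolf, \emph{The Weil--Petersson isometry group}, Geom. Dedicata 93 (2002).

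\bibitem{MST} F. Mazzoli, A. Seppi and A. Tamburelli, \emph{Para-hyperK\"ahler geometry of the deformation space of maximal globally hyperbolic anti-de Sitter three-manifolds}, Mem. Amer. Math. Soc.

\bibitem{MMW} C. McMullen, R. Mukamel and A. Wright, \emph{Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. 185 (2017).

\bibitem{Minsky} Y. Minsky, \emph{Harmonic maps, length, and energy in Teichm\"uller space}, J. Differential Geom. 35 (1992).

\bibitem{Rudin} W. Rudin, \emph{$L^p$-isometries and equimeasurability}, Indiana Univ. Math. J. 25 (1976).

\bibitem{Servan} C. Serv\'an, \emph{Local rigidity of covering constructions and Weil--Petersson subvarieties of the moduli space of curves}, preprint (2025).

\bibitem{Tam} A. Tamburelli, \emph{Global comparison of pseudo-K\"ahler structures on the $\mathrm{SL}(3,\mathbb R)$-Hitchin component}, arXiv:2607.20334.

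\bibitem{Wolf} M. Wolf, \emph{The Teichm\"uller theory of harmonic maps}, J. Differential Geom. 29 (1989).

\bibitem{Wright} A. Wright, \emph{Totally geodesic submanifolds of Teichm\"uller space}, J. Differential Geom. 115 (2020).

\end{thebibliography}

\end{document}
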